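\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title{\bf Degenerate Birkhoff normal forms and stability\\ of elliptic points in analytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Lyapunov stability of elliptic fixed points of area-preserving maps which depend analytically on finitely many parameters, ranging in a compact set. No twist condition and no arithmetic condition is assumed. We prove that instability can occur for at most finitely many rotation numbers. For every other rotation number, rational and Liouville ones included, either a Birkhoff coefficient of bounded order is non-zero or the map is analytically conjugate to a rotation. We deduce that, in an analytic family of exact perturbations of a twist map, a resonant circle either persists or leaves a Lyapunov stable periodic orbit, for every small value of the parameters and however degenerate the Melnikov function is. Finally, for analytic families of elliptic equilibria with two or three degrees of freedom, we obtain invariant tori of positive measure for all non-resonant frequencies outside a subanalytic set of positive codimension.
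\end{abstract}

\section{Introduction}\label{sec:1}

In 1927 Birkhoff asked whether an elliptic fixed point of a real analytic area-preserving map is Lyapunov stable whenever its rotation number is irrational \cite[p.~227]{Bi}. There are two classical sufficient conditions. One concerns the nonlinear terms: by Moser's theorem the point is stable if some coefficient of its Birkhoff normal form does not vanish \cite{SM}. The other is arithmetic: R\"ussmann proved that the point is stable if its rotation number is a Bruno number \cite{R}.

Some condition is needed. Unstable points with rational rotation number are classical, and were characterised by Sim\'o \cite{S}. For irrational rotation numbers Birkhoff's question was recently answered in the negative by Berger \cite{Be}.

This leaves open the form in which the problem is met in mechanics. There the map depends analytically on some parameters, such as the energy, the masses or an eccentricity, and one wants to know how often a linearly stable orbit can be unstable. R\"ussmann's theorem confines the unstable rotation numbers to a set of measure zero. However, this set contains all the rationals and a residual set of irrationals, so that the theorem does not give stability on any interval. For that purpose one usually computes Birkhoff coefficients, model by model. The first one has zeroes even in generic one-parameter families \cite{Mo}, and there is no guarantee that the computation will ever produce a non-zero coefficient.

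The closest earlier argument we know is due to Oliffson Kamphorst and Pinto de Carvalho \cite{OP}, who studied a one-parameter family of billiard orbits. They observed that either some Birkhoff coefficient is not identically zero along the family, and then Moser's theorem applies off its zeroes, or all coefficients vanish on an interval, and then one can select a parameter with Diophantine rotation number. In the second case the rational and Liouville parameters remain undecided. Analytic dependence on parameters has also been used in linearisation problems by P\'erez-Marco \cite{PM}, for polynomial families with fixed linear part.

The same difficulty appears in the theory of subharmonic orbits. Since Poincar\'e \cite{P} it is known that a resonant circle of an integrable system breaks into elliptic and hyperbolic periodic orbits if the Melnikov function has simple zeroes, and Moser's theorem then shows that the elliptic ones are stable. The Poincar\'e--Birkhoff theorem provides periodic orbits without any non-degeneracy, but says nothing on their Lyapunov stability. The parameters for which the whole circle persists have been studied in \cite{AMS,FS}.

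With more degrees of freedom one asks instead whether an elliptic point is surrounded by invariant tori of positive measure. Eliasson, Fayad and Krikorian \cite{EFK} proved this when the normal form is non-degenerate in the sense of R\"ussmann. Herman conjectured it for all Diophantine frequencies, and a proof is given in a recent preprint by Yuan \cite{Y}. Neither result covers a degenerate normal form with Liouville frequencies.

We shall show that, for analytic families, all these degenerate cases can be decided outside a very small set of frequencies. With the parameters restricted to a compact set, the picture is the following.

\begin{itemize}
\item There is a \emph{finite} set of rotation numbers outside which every elliptic fixed point of the family is Lyapunov stable. In particular, in a one-parameter family with non-constant trace only finitely many members are linearly elliptic and unstable.
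\item Outside that finite set, either one of the first $N$ Birkhoff coefficients is non-zero, with $N$ depending only on the family, or the map is analytically conjugate to a rotation.
\item The family may contain parabolic and hyperbolic members. Thus the unstable rotation numbers cannot accumulate even at a bifurcation.
\item If a resonant circle of a twist map is perturbed within an exact analytic family, then for \emph{every} small value of the parameters either the circle persists or there is a Lyapunov stable periodic orbit near it.
\item For families of equilibria with two or three degrees of freedom, and non-resonant frequencies outside a subanalytic set of positive codimension, a degenerate normal form forces analytic integrability. Hence there are invariant tori of positive measure, with no Diophantine condition.
\end{itemize}

These statements have some limits. The finite set and the number $N$ are not computed. Nothing is gained for a family whose rotation number is constant, as must be the case in view of \cite{Be}; likewise the last statement is informative only if the frequencies fill a set with interior. When the results on maps are applied to periodic orbits of autonomous systems, they give stability on the energy level. We do not know whether the last statement, as far as the tori are concerned, extends to four degrees of freedom.

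The proof has three steps. First, the vanishing of all Birkhoff coefficients defines an analytic set of parameters, which is cut out by finitely many equations. This is the idea used by Bautin \cite{Ba} for the centre problem. Up to finitely many rotation numbers, each point of that set lies on an arc of it along which the rotation number varies. Second, a resonant term at a rational point of such an arc would create a non-zero Birkhoff coefficient nearby, so that there are no resonant terms. Third, each small divisor is then matched by a zero of the numerator, and the maximum principle in the rotation number takes the place of the arithmetic condition. That the absence of resonant obstructions at all orders implies convergence was shown by de la Llave \cite{L} for perturbations of integrable Hamiltonians; here that absence is a conclusion rather than an assumption.

Section \ref{sec:2} fixes the notation and expresses formal linearisability through polynomial equations. Section \ref{sec:3} contains the first step and the main results, Theorems \ref{thm:1} and \ref{thm:2}. The other two steps are carried out in Sections \ref{sec:4} and \ref{sec:5}. Section \ref{sec:6} deals with subharmonic orbits, and Section \ref{sec:7} with equilibria (Theorem \ref{thm:3}). Appendix \ref{app:A} gives examples showing that Theorem \ref{thm:1} is sharp, and Appendix \ref{app:B} contains the iteration needed in Section \ref{sec:7}.

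\section{Set-up}\label{sec:2}

Let $P\subset\R^d$ be open and $K\subset P$ compact, and consider maps $f_\lambda$ of the plane, with $\lambda\in P$.

\begin{hypothesis}\label{hyp:1}
The map $(\lambda,x)\mapsto f_\lambda(x)$ is real analytic in a neighbourhood of $P\times\{0\}$, and one has $f_\lambda(0)=0$ and $\det Df_\lambda\equiv1$.
\end{hypothesis}

Maps preserving an analytic area form $\rho_\lambda\,dx_1\wedge dx_2$ are included, because one can take $\int_0^{x_2}\rho_\lambda\,dx_2$ as second coordinate. The origin is \emph{stable} if each of its neighbourhoods contains an invariant one.

Let $\tau(\lambda)$ be the trace of $A=Df_\lambda(0)$. We call $\lambda$ \emph{elliptic} if $|\tau(\lambda)|<2$, and then define the \emph{rotation number} $\omega=\omega(\lambda)\in(0,1/2)$ by $\tau=2\cos2\pi\omega$. The matrix $J=(A-\cos2\pi\omega)/\sin2\pi\omega$ has square $-1$, and in the basis $(e_1,Je_1)$ the map $A$ is the rotation by $2\pi\omega$. This change of basis is analytic in $\lambda$ and respects Hypothesis \ref{hyp:1}.

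We say that $\omega$ is \emph{non-resonant up to order $s$} if $k\omega\notin\Z$ for $1\le k\le s$. If this holds with $s=M+1$, an analytic area-preserving change of coordinates brings $f_\lambda$ to the form
\begin{equation}\label{eq:bnf}
z\mapsto z\exp i\Big(2\pi\omega+\sum_{3\le 2l+1\le M}b_l|z|^{2l}\Big)+O(|z|^{M+1}),\qquad z=x_1+ix_2 .
\end{equation}
The real numbers $b_l$ are the \emph{Birkhoff coefficients}. We shall use two forms of Moser's theorem \cite[\S\S32--34]{SM}.

\begin{itemize}
\item[(M1)] If $\omega$ is non-resonant up to order $2l+2$ and $b_l\ne0$, the origin is stable.
\item[(M2)] Given an annulus $\T\times[\nu_1,\nu_2]$ and a complex neighbourhood of it, there is $\kappa>0$ with the following property. Let $0<\gamma\le1$, and let $(\varphi,\nu)\mapsto(\varphi+\gamma\nu+F_1,\nu+F_2)$ be real analytic, with $|F_1|+|F_2|<\kappa\gamma$ in that neighbourhood. If each simple closed curve going round the annulus meets its image, then there is an invariant curve going round the annulus.
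\end{itemize}

The coefficients $b_l$ are singular at the resonances and at $\tau=\pm2$, so we replace them by polynomial expressions. Let $\PP_M$ be the space of complex polynomials in $x$ without constant term, modulo terms of degree larger than $M$. An invertible holomorphic germ $f$ of $(\C^2,0)$ acts on it by
\[
T_M(f)\,\psi=\psi\circ f .
\]
We call $f$ \emph{formally linearisable} if $T_M(f)$ is diagonalisable for all $M$. This property is invariant under conjugacy. The name is justified by the Poincar\'e--Dulac theorem and the following remark.

\begin{lemma}\label{lem:1}
Suppose that $\Lambda=Df(0)$ and $T_M(f)$ are diagonalisable, and that the $M$-jet of $f$ commutes with $\Lambda$. Then this jet equals $\Lambda$.
\end{lemma}

\begin{proof}
One has $T_M(f)=T_M(\Lambda)U$, where $U$ is unipotent and commutes with the diagonalisable operator $T_M(\Lambda)$. The uniqueness of the Jordan decomposition gives $U=1$.
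\end{proof}

If $\mu^{\pm1}$ are the eigenvalues of $Df_\lambda(0)$, those of $T_M(f_\lambda)$ are among the numbers $\mu^k$ with $|k|\le M$. For every $\lambda\in P$, elliptic or not, set
\begin{equation}\label{eq:delta}
\Delta_M(\lambda):=\prod_{k=-M}^{M}\big(T_M(f_\lambda)-\mu^k\big).
\end{equation}
Since $\mu^k+\mu^{-k}$ is a polynomial in $\tau$, the entries of $\Delta_M$ are polynomials in the Taylor coefficients of $f_\lambda$.

\begin{lemma}\label{lem:2}
Let $\lambda$ be elliptic, with $\omega$ non-resonant up to order $2M$. Then the following are equivalent: $\Delta_M(\lambda)=0$; $T_M(f_\lambda)$ is diagonalisable; $b_l=0$ whenever $2l+1\le M$.
\end{lemma}

\begin{proof}
The numbers $\mu^k$ in \eqref{eq:delta} are distinct, which gives the first equivalence. The second follows from Lemma \ref{lem:1} applied to \eqref{eq:bnf}.
\end{proof}

\section{The degenerate set and main results}\label{sec:3}

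We need two facts from analytic geometry.

\begin{itemize}
\item[(A1)] Given any collection of holomorphic functions on an open subset of $\C^d$ and a compact subset of it, finitely many of the functions have the same common zeroes in the compact set as the whole collection \cite[\S5.7]{Ch}.
\item[(A2)] If $Z\subset\R^d$ is compact and semianalytic, and $F$ is an analytic map defined near $Z$, then $Z$ is a finite union of connected semianalytic sets, each of which is an analytic submanifold on which $F$ has constant rank. This is \cite[Lemma 3.4]{BM} applied to the graph of $F$ over $Z$.
\end{itemize}

\begin{lemma}\label{lem:3}
Under Hypothesis \ref{hyp:1} there are an integer $N$ and a finite set $E\subset(0,1/2)$ such that, for each elliptic $\lambda\in K$ with $\omega(\lambda)\notin E$, at least one of the following holds.
\begin{itemize}
\item[(i)] For some $l\le N$, $\omega(\lambda)$ is non-resonant up to order $2l+2$ and $b_l\neq0$.
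\item[(ii)] The point $\lambda$ lies on an open analytic arc in $P$, parametrised by the rotation number, along which every map with irrational rotation number is formally linearisable.
\end{itemize}
\end{lemma}

\begin{proof}
Finitely many closed balls contained in $P$ cover $K$, so we may suppose that $K$ is such a ball. The Taylor coefficients of $f_\lambda$, and therefore the entries of all the $\Delta_M$, are holomorphic in one complex neighbourhood of $K$. By (A1) there is $N$ such that the \emph{degenerate set}
\[
Z:=\{\lambda\in K:\ \Delta_M(\lambda)=0\text{ for all }M\}
\]
is defined by the equations with $M\le N$. In particular it is semianalytic. Decompose it according to (A2), with $F=\tau$. On each piece of rank zero the trace is constant. Let $E$ consist of the rotation numbers of the elliptic pieces of rank zero, together with the rationals in $(0,1/2)$ with denominator at most $2N$.

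Take $\lambda\in K$ elliptic with $\omega(\lambda)\notin E$. If $\lambda\notin Z$, then $\Delta_M(\lambda)\ne0$ for some $M\le N$, and Lemma \ref{lem:2} gives (i). If $\lambda\in Z$, it belongs to a piece of rank one. This piece contains an analytic arc through $\lambda$ on which $\tau$, and hence $\omega$, is a coordinate. By Lemma \ref{lem:2} this arc satisfies (ii).
\end{proof}

Case (ii) is settled by the next result, which is proved in Sections \ref{sec:4} and \ref{sec:5}.

\begin{proposition}\label{prop:1}
Let $W\subset(0,1/2)$ be an open interval, and let $f_\omega$, $\omega\in W$, satisfy Hypothesis \ref{hyp:1} and have rotation number $\omega$. Suppose that $f_\omega$ is formally linearisable for every irrational $\omega\in W$. Then, for every $\omega\in W$, a real analytic local diffeomorphism conjugates $f_\omega$ to the rotation by $2\pi\omega$.
\end{proposition}

\begin{theorem}\label{thm:1}
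Let $f_\lambda$ satisfy Hypothesis \ref{hyp:1}, and let $K\subset P$ be compact. There is a finite set $E$ such that the origin is stable for every elliptic $\lambda\in K$ with $\omega(\lambda)\notin E$. More precisely, there is an integer $N$ such that, for each such $\lambda$, either one of $b_1,\dots,b_N$ is defined and non-zero, or $f_\lambda$ is analytically conjugate to a rotation near the origin.
\end{theorem}

\begin{proof}
Take $E$ and $N$ from Lemma \ref{lem:3}. In case (i) stability follows from (M1). In case (ii) apply Proposition \ref{prop:1} to the arc.
\end{proof}

The set $K$ is allowed to contain points with $\tau=2$. This makes Theorem \ref{thm:1} applicable to periodic orbits at their birth. Consider maps $f_\lambda$ of the cylinder, with coordinates $(\theta,y)\in\T\times\R$, defined near the circle $C=\{y=0\}$ for $\lambda$ near $0\in\R^d$.

\begin{hypothesis}\label{hyp:2}
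The map $(\lambda,\theta,y)\mapsto f_\lambda(\theta,y)$ is real analytic, and the form $f_\lambda^*(y\,d\theta)-y\,d\theta$ is exact. The circle $C$ is invariant under $f_0$. For some $q\geq1$ the map $f_0^q=(\Theta,Y)$ is the identity on $C$ and satisfies $\partial_y\Theta\ne0$ there.
\end{hypothesis}

The standard example is the period map of an analytic time-periodic Hamiltonian $H_0(y)+H_1(\theta,y,t;\lambda)$, where $H_1$ vanishes for $\lambda=0$, the frequency $H_0'(0)$ is commensurate with that of the forcing, and $H_0''(0)\neq0$. Nothing else is required of $H_1$.

\begin{theorem}\label{thm:2}
Under Hypothesis \ref{hyp:2} there is a neighbourhood $U$ of $0\in\R^d$ such that, for every $\lambda\in U$, either $f_\lambda$ has an analytic invariant circle close to $C$ on which $f_\lambda^q$ is the identity, or $f_\lambda^q$ has a stable fixed point close to $C$.
\end{theorem}

The proof, given in Section \ref{sec:6}, shows more: in the second case every local minimum of the reduced action gives a stable orbit.

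\section{Formal linearisation at the resonances}\label{sec:4}

In this section and in the next one $f_\omega$ is as in Proposition \ref{prop:1}, and its linear part has been made equal to the rotation by $2\pi\omega$. We write $I=|x|^2/2$, and $X_h=(-\partial_2h,\partial_1h)$ for the Hamiltonian vector field of a function $h$.

\begin{lemma}\label{lem:4}
Let $h\neq0$ be a real homogeneous polynomial of degree $m\ge3$, and let $M=2m-3$. Then the derivation $X_{I+h}$ is not diagonalisable on $\PP_M$.
\end{lemma}

This is a finite order version of the known fact that such centres are never isochronous \cite{CD}.

\begin{proof}
An area-preserving change of coordinates turns $I+h$ into $I+B(I)+O(|x|^{M+2})$, where $B=O(I^2)$ has degree at most $M+1$ in $x$. On $\PP_M$ the operator $X_I$ is diagonalisable, $X_B$ is nilpotent, and they commute. If their sum is diagonalisable, then $B=0$. In that case the small oval $\{I+h=e\}$ encloses the area $2\pi e+O(e^{m-1/2})$.

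On the other hand, write $h=I^{m/2}c(\vartheta)$ in polar coordinates. On the oval one has
\[
I=e-e^{m/2}c(\vartheta)+\frac m2\,e^{m-1}c(\vartheta)^2+o(e^{m-1}),
\]
and the enclosed area is $\int_0^{2\pi}I\,d\vartheta$. Comparing the two expressions we get first $\int c\,d\vartheta=0$ and then $\int c^2\,d\vartheta=0$. As $c$ is real, this contradicts $h\ne0$.
\end{proof}

\begin{lemma}\label{lem:5}
If $p/q\in W$, then $f_{p/q}^{\,q}=\id$. Hence $f_\omega$ is formally linearisable for every $\omega\in W$.
\end{lemma}

\begin{proof}
Put $\delta=2\pi(q\omega-p)$ and $g_\delta=f_\omega^q$. The linear part of $g_\delta$ is the rotation by $\delta$. Suppose $g_0\ne\id$. The lowest homogeneous part of $g_0-\id$ has zero divergence, because $\det Dg_0\equiv1$. So it equals $X_h$, for a real homogeneous polynomial $h\ne0$ of some degree $m\ge3$. Let $M=2m-3$.

For $\delta>0$ set $\rho=\delta^{1/(m-2)}$ and $\hat g_\delta(x)=\rho^{-1}g_\delta(\rho x)$. The rescaling multiplies the terms of degree $j$ by $\rho^{j-1}$. Before the rescaling, the terms with $2\le j<m-1$ are $O(\delta)$, since they vanish at $\delta=0$. Therefore, in the space of $M$-jets,
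\[
\hat g_\delta=\id+\delta X_{I+h}+o(\delta),\qquad T_M(\hat g_\delta)=1+\delta X_{I+h}+o(\delta).
\]
For irrational $\omega$ the operator $T_M(\hat g_\delta)$ is conjugate to $T_M(f_\omega)^q$, hence diagonalisable, and its eigenvalues are among the numbers $e^{ik\delta}$ with $|k|\le M$. Thus
\[
\prod_{k=-M}^{M}\frac{T_M(\hat g_\delta)-e^{ik\delta}}{\delta}=0 .
\]
Letting $\delta\to0$ along such values, we find $\prod_{|k|\le M}(X_{I+h}-ik)=0$ on $\PP_M$. So $X_{I+h}$ is diagonalisable, against Lemma \ref{lem:4}.

Hence $g_0=\id$. Then $T_M(f_{p/q})$ has finite order for every $M$, and is diagonalisable.
\end{proof}

\section{Convergence and proof of Proposition \ref{prop:1}}\label{sec:5}

Fix $\omega_*\in W$, and choose quadratic irrationals $a<\omega_*<b$ in $W$. For $0<\delta\le1$ set
\[
Q(\delta):=\{\omega\in\C:\ a\le\operatorname{Re}\omega\le b,\ |\operatorname{Im}\omega|\le\delta\},\qquad \mu=e^{2\pi i\omega}.
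\]
The constants $c,C$ of this section depend only on $a$ and $b$.

\begin{lemma}\label{lem:6}
Let $k\in\Z\setminus\{0\}$, and let $\psi$ be holomorphic near $Q(\delta)$ and vanish at the points of $[a,b]$ where $k\omega\in\Z$. Then $\psi/(\mu^k-1)$ is holomorphic near $Q(\delta)$, and
\[
\sup_{Q(\delta)}\Big|\frac{\psi}{\mu^k-1}\Big|\le C\big(|k|+\delta^{-1}\big)\sup_{Q(\delta)}|\psi| .
\]
\end{lemma}

\begin{proof}
The zeroes of $\mu^k-1$ are real and simple. One has $|\mu^k-1|\ge c\min\{1,\operatorname{dist}(k\omega,\Z)\}$. This distance is at least $c/|k|$ on the vertical sides of $Q(\delta)$ and at least $\delta$ on the horizontal ones. The maximum principle gives the bound.
\end{proof}

From now on $x=(x_1,x_2)\in\C^2$ denotes the coordinates which equal $(z,\bar z)$ on the real plane, $|x|$ is the maximum norm and $D(r)=\{|x|<r\}$. The linear part of $f_\omega$ is $\Lambda=\operatorname{diag}(\mu,\mu^{-1})$.

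\begin{lemma}\label{lem:7}
Let $f=\Lambda+g$ be a family of germs, holomorphic in $\omega$ near $Q(\delta)$ and formally linearisable for all $\omega\in[a,b]$, with $g=O(|x|^m)$ and $m\ge2$. There is a polynomial map $u$, with terms of degrees $m,\dots,2m-2$ and coefficients holomorphic near $Q(\delta)$, such that $\Phi=\id+u$ satisfies
\[
\Phi^{-1}\circ f\circ\Phi=\Lambda+O(|x|^{2m-1}).
\]
In the supremum norm on $Q(\delta)$, each coefficient of $u$ is at most $C(m+\delta^{-1})$ times the corresponding coefficient of $g$.
\end{lemma}

\begin{proof}
For any $u=O(|x|^m)$ one has
\[
\Phi^{-1}\circ f\circ\Phi=\Lambda+g-(u\circ\Lambda-\Lambda u)+O(|x|^{2m-1}).
\]
The operator $u\mapsto u\circ\Lambda-\Lambda u$ multiplies the monomial $x^\alpha$ by $\mu^{\pm1}(\mu^k-1)$, with $k=\alpha_1-\alpha_2\mp1$; the upper signs refer to the first component and the lower signs to the second.

Fix $\omega\in[a,b]$. We can remove all the monomials of degree at most $2m-2$ with $\mu^k\ne1$, without changing the others up to that degree. The resulting $(2m-2)$-jet commutes with $\Lambda$, so it is linear by Lemma \ref{lem:1}. Thus, for $|\alpha|\le2m-2$, a coefficient of $g$ vanishes at each $\omega\in[a,b]$ with $k\omega\in\Z$. If $k=0$ it vanishes identically, and we set the corresponding coefficient of $u$ equal to zero. If $k\ne0$ we divide by $\mu^{\pm1}(\mu^k-1)$ and use Lemma \ref{lem:6}, with $|k|<2m$.
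\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
The family $f_\omega$ is holomorphic near $Q(\delta_0)\times\{0\}$ for some $\delta_0>0$. By Lemma \ref{lem:5} we can apply Lemma \ref{lem:7} any finite number of times. So we may suppose $f=\Lambda+g$, with $g=O(|x|^m)$ and $m$ as large as we wish. Put $\delta=m^{-1/2}\le\delta_0$. For $r$ small enough,
\begin{equation}\label{eq:ind}
g=O(|x|^m),\qquad |g|\le r\quad\text{on }D(r)\times Q(\delta).
\end{equation}
We show that, if $m$ exceeds a constant depending only on $a,b$, then Lemma \ref{lem:7} reproduces \eqref{eq:ind} with
\[
m_+=2m-1,\qquad \delta_+=m_+^{-1/2},\qquad r_+=re^{-20\delta}.
\]
By the Schwarz lemma for $g$, and by Cauchy's inequalities and Lemma \ref{lem:7} for $u$,
\[
|g|+|u|\le Cm^3e^{-\sqrt m}\,r\le\delta^2r\qquad\text{on }D(re^{-\delta})\times Q(\delta).
\]
Hence $\Phi$ maps $D(r_+)$ into $D(re^{-19\delta})$. Since $|\mu^{\pm1}|\le e^{2\pi\delta}$, $f$ maps the latter into $D(re^{-12\delta})$. Moreover $|Du|\le C\delta$ on $D(re^{-2\delta})$. By the contraction principle $\Phi^{-1}$ is defined on $D(re^{-12\delta})$, and differs there from the identity by at most $\delta^2r$. Therefore
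\[
|\Phi^{-1}\circ f\circ\Phi-\Lambda|\le(e^{2\pi\delta}+2)\,\delta^2r\le r_+\qquad\text{on }D(r_+)\times Q(\delta),
\]
as claimed.

Now iterate. The numbers $\delta$ decrease geometrically, so the radii tend to some $r_\infty>0$. At $\omega=\omega_*$ the compositions of the successive maps $\Phi$ are uniformly bounded on $D(r_\infty)$, and each of their Taylor coefficients is eventually constant. They converge to a holomorphic map. Including the preliminary changes of coordinates, we obtain a germ $\Psi$, tangent to the identity, with $f_{\omega_*}\circ\Psi=\Psi\circ\Lambda$.

Let $\psi$ be the restriction to the real plane of the first component of $\Psi^{-1}$. Then $\psi=z+O(|z|^2)$ is a real analytic local diffeomorphism from $\R^2$ to $\C$, and $\psi\circ f_{\omega_*}=e^{2\pi i\omega_*}\psi$.
\end{proof}

Theorem \ref{thm:1} is now completely proved.

\section{Subharmonic orbits and proof of Theorem \ref{thm:2}}\label{sec:6}

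Assume Hypothesis \ref{hyp:2}, and write $g_\lambda=f_\lambda^q=(\Theta,Y)$, with $\Theta-\theta$ small. Changing the sign of $y$ if necessary, we have $\partial_y\Theta>0$. For $\lambda=0$ area preservation gives $\partial_yY=1$ on $C$. So $(\theta,Y)$ are coordinates in a fixed annulus around $C$, for small $\lambda$. The form
\[
(y-Y)\,d\theta+(\Theta-\theta)\,dY=d\big((\Theta-\theta)Y\big)-(Y\,d\Theta-y\,d\theta)
\]
is the differential of an analytic function $G(\theta,Y;\lambda)$, periodic in $\theta$. Thus
\begin{equation}\label{eq:gen}
y=Y+G_\theta,\qquad\Theta=\theta+G_Y .
\end{equation}
At $\lambda=0$, $Y=0$ one has $G_\theta=G_Y=G_{\theta Y}=0$ and $G_{YY}>0$. Hence the equation $G_Y=0$ has a unique small solution $Y=\eta_\lambda(\theta)$. We define the \emph{reduced action}
\[
V_\lambda(\theta):=G(\theta,\eta_\lambda(\theta);\lambda).
\]
The fixed points of $g_\lambda$ near $C$ are the points $(\theta,\eta_\lambda(\theta))$ with $V'_\lambda(\theta)=0$, and $V_0$ is constant. Differentiating \eqref{eq:gen}, we find at such a fixed point
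\begin{equation}\label{eq:trace}
\operatorname{tr}Dg_\lambda=2-\frac{G_{\theta\theta}G_{YY}-G_{\theta Y}^2}{1+G_{\theta Y}}
=2-\frac{G_{YY}}{1+G_{\theta Y}}\,V_\lambda'' .
\end{equation}

\begin{lemma}\label{lem:8}
For $\lambda$ small enough, every local minimum of $V_\lambda$ with $V_\lambda''>0$ gives a stable fixed point of $g_\lambda$.
\end{lemma}

\begin{proof}
Consider the germs $x\mapsto g_\lambda(w+x)-g_\lambda(w)$, with parameters $(\lambda,w)$. They satisfy Hypothesis \ref{hyp:1}. Apply Theorem \ref{thm:1}, with $\lambda$ in a small closed ball and $w\in[0,2\pi]\times[-y_0,y_0]$ for a small $y_0>0$. As $E$ is finite, there is $\sigma>0$ such that each of these germs with trace in $(2-\sigma,2)$ is stable. Since $V_\lambda''\to0$ uniformly as $\lambda\to0$, formula \eqref{eq:trace} shows that for small $\lambda$ the traces in question lie in this interval.
\end{proof}

A degenerate minimum gives a parabolic point, whose stability is an instance of Sim\'o's criterion \cite{S}; see also \cite{AE}. For completeness we prove the case we need.

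\begin{lemma}\label{lem:9}
For $\lambda$ small enough, every strict local minimum $\theta_*$ of $V_\lambda$ with $V_\lambda''(\theta_*)=0$ gives a stable fixed point of $g_\lambda$.
\end{lemma}

\begin{proof}
By analyticity $V'_\lambda$ has a zero of odd order $2k-1$ at $\theta_*$, with $k\ge2$ and positive leading coefficient. In the coordinates $u=\theta-\theta_*$, $v=\Theta-\theta$ the map reads
\[
(u,v)\mapsto\big(u+v,\ v+\phi(u,v)\big).
\]
A point $(\theta,y)$ with $v=0$ is sent to $(\theta,y-V_\lambda'(\theta))$, and $\partial_yv>0$. Hence $\phi(u,0)=-cu^{2k-1}+O(u^{2k})$, with $c>0$.

The map preserves an analytic area form, and moves $(u,0)$ by $O(u^{2k-1})$. So its Jacobian $1+\phi_v-\phi_u$ equals $1+O(u^{2k-1})$ at that point, and $\phi_v(u,0)=O(u^{2k-2})$. After the substitution $(u,v)\to(\varepsilon u,\varepsilon^kv)$ the map therefore becomes
\[
(u,v)\mapsto(u,v)+\gamma\,(v,-cu^{2k-1})+O(\gamma\varepsilon),\qquad\gamma=\varepsilon^{k-1},
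\]
uniformly on bounded complex sets.

The vector field $(v,-cu^{2k-1})$ has closed orbits, whose frequency $\nu$ is proportional to the power $(k-1)/2k$ of the energy. On a fixed annulus of such orbits take as coordinates $\nu$ and the angle variable $\varphi$. The map takes the form required in (M2), with $F_1,F_2=O(\gamma\varepsilon)$. Each simple closed curve around the origin meets its image, by area preservation. So for every small $\varepsilon$ there is an invariant curve around the origin, and in the original variables these curves shrink to the fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
If $V_\lambda$ is constant, the graph of $\eta_\lambda$ is the set of all fixed points of $f_\lambda^q$ near $C$, and is therefore invariant under $f_\lambda$. Otherwise the analytic periodic function $V_\lambda$ has a minimum, and all its local minima are strict. Lemmas \ref{lem:8} and \ref{lem:9} apply to them.
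\end{proof}

\section{Equilibria with two or three degrees of freedom}\label{sec:7}

We now turn to Hamiltonians on $\R^{2n}$, with actions $I_j=(x_j^2+y_j^2)/2$.

\begin{hypothesis}\label{hyp:3}
One has $n=2$ or $n=3$, the function $H_\lambda(x,y)$ is real analytic near $P\times\{0\}$, and $H_\lambda=\omega(\lambda)\cdot I+O(|(x,y)|^3)$.
\end{hypothesis}

The frequencies may have any signs. If $\omega$ is \emph{non-resonant}, that is $k\cdot\omega\ne0$ for all $k\in\Z^n\setminus\{0\}$, then $H$ has a unique formal Birkhoff normal form $\NN(I)=\omega\cdot I+O(|I|^2)$. It is \emph{degenerate} if $\gamma\cdot\nabla\NN\equiv0$ for some unit vector $\gamma\in\R^n$. By \cite{EFK}, if $\omega$ is non-resonant and $\NN$ is not degenerate, every neighbourhood of the origin contains a set of positive measure filled by invariant Lagrangian tori.

We use the coordinates $\zeta=(\xi,\eta)$, with $\xi=(x-iy)/\sqrt2$ and $\eta=(x+iy)/\sqrt2$, so that $I_j=\xi_j\eta_j$. We denote by $F_k$ the sum of the monomials $\xi^\alpha\eta^\beta$ of a function $F$ with $\alpha-\beta=k$. If $N$ depends only on $I$, then
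\begin{equation}\label{eq:br}
\{F_k,N\}=i(k\cdot\nabla N)F_k,\qquad \{F_{-k},G_k\}=-i\,k\cdot\nabla(F_{-k}G_k),
\end{equation}
where $\nabla$ is the gradient in $I$.

In the next two lemmas $B\subset\R^n$ is an open ball which meets no hyperplane $k\cdot\omega=0$ with $\max_j|k_j|=1$, and $H_\omega$, $\omega\in B$, is a family satisfying Hypothesis \ref{hyp:3}, with frequency vector $\omega$. We suppose that its normal form is degenerate for every non-resonant $\omega\in B$.

\begin{lemma}\label{lem:10}
Let $H_\omega=N(I,\omega)+R(\zeta,\omega)$, with $N$ and $R$ real analytic, $R=O(|\zeta|^m)$ and $m\ge3$. Let $h$ be the part of degree $m$ of $R$. Then, for all $k\ne0$, one has $h_k=0$ at the points $\omega\in B$ with $k\cdot\omega=0$.
\end{lemma}

\begin{proof}
For non-resonant $\omega$, compose $H_\omega$ with the formal time-one map of $\sum_{k\ne0}R_k/(i\,k\cdot\nabla N)$. The result is $N+R_0+O(|\zeta|^{2m-2})$, and averaging the terms of degree $2m-2$ with the help of \eqref{eq:br} gives
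\begin{equation}\label{eq:second}
\NN=N+R_0-\frac12\sum_{k\ne0}\frac{k\cdot\nabla(h_kh_{-k})}{k\cdot\omega}+O(|\zeta|^{2m-1}).
\end{equation}
The sum is finite.

Suppose that the statement is false. Then there are a primitive vector $k$ and a point $\omega_0\in B$, with $k\cdot\omega_0=0$, at which $h_{lk}\ne0$ for some $l\ne0$. We can choose $\omega_0$ outside the other hyperplanes which occur in \eqref{eq:second}. At $\omega_0$ set
\[
S(I):=\sum_{l\ne0}h_{lk}h_{-lk}.
\]
For real $x,y$ one has $S=\sum|h_{lk}|^2$, so $S$ is a non-zero polynomial. It is divisible by $I_j^{|k_j|}$ for each $j$.

Let $\omega\to\omega_0$ through non-resonant values, in such a way that the corresponding unit vectors $\gamma$ converge. By \eqref{eq:second}, the part of degree $m-1$ in $I$ of $(k\cdot\omega)\NN$ tends to $-\frac12k\cdot\nabla S$. Hence the limit $\gamma$ satisfies
\[
\gamma\cdot\omega_0=0,\qquad\gamma\cdot\nabla(k\cdot\nabla S)=0 .
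\]
Note that, if a non-zero polynomial $F$ is divisible by $I_j$ and $\gamma\cdot\nabla F=0$, then $\gamma_j=0$. Indeed, otherwise $F$ would be constant along lines all of which meet $\{I_j=0\}$.

By the choice of $B$ some component of $k$, say $k_1$, has modulus at least $2$. Write $S=I_1^aS_0+O(I_1^{a+1})$, where $a\ge2$ and $S_0\ne0$ is independent of $I_1$. Then
\[
k\cdot\nabla S=ak_1I_1^{a-1}S_0+O(I_1^a)
\]
is non-zero and divisible by $I_1$. So $\gamma_1=0$, and consequently $\gamma\cdot\nabla S_0=0$. But $S_0$ is divisible by $I_j$ for every other $j$ with $k_j\ne0$, so that $\gamma_j=0$ for these $j$ as well.

Thus $k$ and $\gamma$ have disjoint supports. Both are orthogonal to $\omega_0$, which has no zero component, so each has at least two non-zero components. This requires $n\ge4$.
\end{proof}

For $n=4$ the lemma is false: adding two uncoupled harmonic oscillators to any family with two degrees of freedom produces a degenerate normal form.

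\begin{lemma}\label{lem:11}
For every $\omega\in B$ there is a real analytic symplectic germ $\Psi$, tangent to the identity, such that $H_\omega\circ\Psi$ depends only on the actions.
\end{lemma}

Since the normal form need not be linear, the scheme of Section \ref{sec:5} has to be modified. We give the details in Appendix \ref{app:B}.

\begin{theorem}\label{thm:3}
Let $H_\lambda$ satisfy Hypothesis \ref{hyp:3}, and let $K\subset P$ be compact. There is a compact subanalytic set $E\subset\R^n$, of dimension less than $n$, with the following property. If $\lambda\in K$, $\omega(\lambda)\notin E$ and $\omega(\lambda)$ is non-resonant, then either the normal form of $H_\lambda$ is not degenerate, or it is attained by a convergent symplectic transformation. In both cases every neighbourhood of the origin contains a set of positive measure filled by invariant Lagrangian tori.
\end{theorem}

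\begin{proof}
Again we may suppose that $K$ is a closed ball. Degeneracy means that all the $n\times n$ minors formed with the Taylor coefficients of $\nabla\NN$ vanish. Multiplied by a suitable product of factors $k\cdot\omega$, each minor becomes a polynomial in the Taylor coefficients of $H_\lambda$. By (A1) the set $Z\subset K$ where all these polynomials vanish is semianalytic.

Decompose $Z$ according to (A2), with $F=\omega$. Let $E$ be the union of the closures of the images of the pieces of rank less than $n$, and of the intersections of $\omega(K)$ with the hyperplanes $k\cdot\omega=0$, $\max_j|k_j|=1$. This set is compact and subanalytic, and has dimension less than $n$.

Let $\omega(\lambda)\notin E$ be non-resonant, and let the normal form be degenerate. Then $\lambda$ lies in a piece of rank $n$. A local analytic section of $\omega$ through $\lambda$, within that piece, gives a family to which Lemma \ref{lem:11} applies. In the new coordinates all the small tori $\{I=\mathrm{const}\}$ are invariant. In the non-degenerate case the tori are provided by \cite{EFK}.
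\end{proof}

\appendix

\section{On the sharpness of Theorem \ref{thm:1}}\label{app:A}

Let $\phi_h$ be the time-one map of $X_h$, and consider the family $f_\omega=e^{2\pi i\omega}\phi_{h_\omega}$, with $h_\omega=O(|z|^3)$. Suppose that $h_\omega=c\operatorname{Re}z^q$, with $c>0$, at a point $\omega=p/q\in(0,1/2)$. Then the flow commutes with the rotation, and $f_\omega^q$ is its time-$q$ map. The ray $\arg z=\pi/2q$ is invariant, and on it $d|z|/dt=cq|z|^{q-1}$. So the origin is unstable.

\emph{The set $E$ can be arbitrarily large.} Given finitely many rationals $p_j/q_j\in(0,1/2)$, take $h_\omega=\sum_j\ell_j(\omega)\operatorname{Re}z^{q_j}$, where the $\ell_j$ are the Lagrange interpolation polynomials for these points. All the $p_j/q_j$ must belong to $E$. Irrational numbers occur too, for any family containing Berger's example \cite{Be}.

\emph{Analyticity in the parameters is needed.} Take a sequence of distinct rationals $p_j/q_j$ converging monotonically to a point of $(0,1/2)$. Replace the $\ell_j$ by bump functions with disjoint supports, positive at $p_j/q_j$, and with sufficiently rapidly decreasing sizes. The family is $C^\infty$, each of its members is analytic, and infinitely many rotation numbers in a compact interval are unstable.

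\emph{Area preservation is needed.} The maps $z\mapsto e^{2\pi i\omega}z+z^2$ are formally linearisable for all irrational $\omega$. By the Leau--Fatou theorem they are unstable for all rational $\omega$. So both Lemma \ref{lem:5} and Theorem \ref{thm:1} fail for this family.

\section{Proof of Lemma \ref{lem:11}}\label{app:B}

Fix $\omega_*\in B$, and let $B(s)\subset\C^n$ be the Euclidean ball with centre $\omega_*$ and radius $s$. Choose $s_0$ so small that the real points of $B(2s_0)$ lie in $B$, and that $H$ is holomorphic for $\omega\in B(2s_0)$ and small $\zeta$. Let $\Pi_k\subset\C^n$ be the hyperplane $k\cdot\omega=0$. If $\Pi_k$ meets $B(s)$, the intersection contains real points, and a holomorphic function on it which vanishes at these points is zero.

By Lemma \ref{lem:10}, therefore, the quotients $h_k/(k\cdot\omega)$ in each ordinary step of Birkhoff normalisation are holomorphic on $B(2s_0)$. After finitely many steps we have $H=N+R$, with $R=O(|\zeta|^m)$ and $m$ as large as we wish. Replacing $H(\zeta)$ by $\rho^{-2}H(\rho\zeta)$, we can then make $N-\omega\cdot I$ and $R$ arbitrarily small on $\{|\zeta|<2\}\times B(3s_0/2)$. Here $|\zeta|$ and $|I|$ are maximum norms.

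\medskip\noindent\emph{The inductive assumption.} We parametrise the domains by the frequency $\Omega=\nabla N$. At each step we have numbers $1/2\le r\le1$ and $s_0/2\le s\le s_0$, and a holomorphic map $w(I,\Omega)$ on $\{|I|<r^2\}\times B(s)$. It satisfies $w(0,\Omega)=\Omega$, and the differential of $w-\Omega$ has norm at most $1/2$. On
\[
\DD(r,s):=\big\{(\zeta,\omega):\ |\zeta|<r,\ \omega=w(I,\Omega),\ \Omega\in B(s)\big\}
\]
we have $H=N(I,\omega)+R(\zeta,\omega)$, with
\begin{equation}\label{eq:indB}
\nabla N(I,w(I,\Omega))=\Omega,\qquad R=O(|\zeta|^m),\qquad|R|\le1 .
\end{equation}
All functions are holomorphic, and real for real $x,y,\omega$. Initially this holds with $r=1$, $s=s_0$ and the bound $1/4$ in place of $1/2$.

Put $\delta=m^{-1/2}$, $B_j=B(se^{-j\delta})$ and $\DD_j=\DD(re^{-j\delta},se^{-j\delta})$, for $j\le5$. The constants $c,C$ below depend only on $s_0$ and $\omega_*$. The change of variables $(\zeta,\Omega)\mapsto(\zeta,\omega)$ is uniformly bi-Lipschitz, and $\DD_j$ contains the $c\delta$-neighbourhood of $\DD_{j+1}$. We call a quantity \emph{negligible} if it is bounded by $Cm^Ce^{-\sqrt m}$. By Cauchy's inequalities, derivatives of bounded order of a function which is negligible on $\DD_j$ are negligible on $\DD_{j+1}$. By the Schwarz lemma at fixed $\Omega$, the function $R$ is negligible on $\DD_1$, and then so is each $R_k$.

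\medskip\noindent\emph{The change of coordinates.} If $\Pi_k$ meets $B_1$, there is a holomorphic retraction $\pi_k=\pi_{-k}$ of $B_1$ onto $\Pi_k\cap B_1$ which commutes with complex conjugation. Indeed, a real similarity takes $B_1$ to the unit ball and $\Pi_k$ to $\{\Omega_1=t\}$, with $-1<t<1$, and there we can use
\[
(\Omega_1,\Omega')\mapsto\Big(t,\ \frac{1-t^2}{1-t\Omega_1}\,\Omega'\Big).
\]
In the variables $(\zeta,\Omega)$ set $\rho_k=R_k(\zeta,\pi_k\Omega)$ if $\Pi_k$ meets $B_1$, and $\rho_k=0$ otherwise. Define
\[
\chi:=\sum_{0<|k|_1\le2m}\frac{R_k-\rho_k}{i\,k\cdot\Omega}.
\]
This function is holomorphic on $\DD_1$, real, and $O(|\zeta|^m)$. It is negligible on $\DD_2$. For each term this is clear where $|k\cdot\Omega|\ge c\delta/2$; elsewhere it follows from the maximum principle on the disc of radius $c\delta$ centred at $\Omega$ in the direction $k$.

The time-one map $\phi$ of $\chi$, taken at fixed $\omega$, therefore sends $\DD_4$ into $\DD_3$, and $\phi-\id$ is negligible. Write
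\[
H\circ\phi=N_++R_+,\qquad N_+=N+R_0 .
\]
As $\nabla N=\Omega$ is bounded, $R_+$ is negligible on $\DD_4$. By \eqref{eq:br}, and because $R_k=O(|\zeta|^{|k|_1})$,
\[
R_+=\sum_{0<|k|_1\le2m}\rho_k+O(|\zeta|^{2m-2}).
\]

We claim that $R_+=O(|\zeta|^{2m-2})$. As a family of germs at $\zeta=0$, the Hamiltonian $H\circ\phi$ is defined for all $\omega\in B_1$, and it has the same normal forms as $H$. Suppose that the lowest non-zero homogeneous part $h$ of $R_+$ has degree less than $2m-2$. Then $h$ is also the lowest part of $\sum\rho_k$. Since $\Omega=\omega+O(|\zeta|^2)$, each non-zero $h_k$ satisfies $h_k(\zeta,\omega)=h_k(\zeta,\pi_k\omega)$. But $h_k$ vanishes on $\Pi_k\cap B_1$, by Lemma \ref{lem:10} applied to $N_++R_+$. So $h=0$, and the claim follows.

\medskip\noindent\emph{Conclusion.} The new frequency is $\Omega_+=\Omega+\nabla R_0$, and the correction is negligible together with its first derivatives on $\DD_3$. Hence we can solve for $\Omega$, and obtain a map $w_+(I,\Omega_+)$ on the domain given by
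\[
r_+=re^{-5\delta},\qquad s_+=se^{-5\delta}.
\]
The difference $w_+-w$ is negligible in the $C^1$ norm, and the new domain is contained in $\DD_4$. Thus \eqref{eq:indB} holds again, with $m_+=2m-2$.

If the initial $m$ is large, the sum of the numbers $\delta$ and the sum of the negligible corrections over all the steps are small. So the bounds on $r$, $s$ and $w$ are maintained. All the domains then contain $\{|\zeta|<c\}\times\{\omega_*\}$. On this set the compositions of the successive maps $\phi$ are uniformly bounded, and each of their Taylor coefficients is eventually constant. They converge to a real analytic symplectic germ $\Psi$, and the Taylor series of $H_{\omega_*}\circ\Psi$ depends only on the actions. Undoing the rescaling and the preliminary steps completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{AE} D. Aharonov, U. Elias, \emph{Parabolic fixed points, invariant curves and action-angle variables}, Ergodic Theory Dynam. Systems {\bf 10} (1990), 231--245.

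\bibitem{AMS} M.-C. Arnaud, J.E. Massetti, A. Sorrentino, \emph{On the fragility of periodic tori for families of symplectic twist maps}, Adv. Math. {\bf 429} (2023), 109175.

\bibitem{Ba} N.N. Bautin, \emph{On the number of limit cycles which appear with the variation of coefficients from an equilibrium position of focus or center type}, Mat. Sb. {\bf 30} (1952), 181--196.

\bibitem{Be} P. Berger, \emph{Analytic pseudo-rotations II: a principle for spheres, disks and annuli}, preprint, 2024.

\bibitem{BM} E. Bierstone, P.D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES {\bf 67} (1988), 5--42.

\bibitem{Bi} G.D. Birkhoff, \emph{Dynamical Systems}, American Mathematical Society, New York, 1927.

\bibitem{Ch} E.M. Chirka, \emph{Complex Analytic Sets}, Kluwer, Dordrecht, 1989.

\bibitem{CD} C.J. Christopher, J. Devlin, \emph{Isochronous centers in planar polynomial systems}, SIAM J. Math. Anal. {\bf 28} (1997), 162--177.

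\bibitem{EFK} L.H. Eliasson, B. Fayad, R. Krikorian, \emph{KAM-tori near an analytic elliptic fixed point}, Regul. Chaotic Dyn. {\bf 18} (2013), 801--831.

\bibitem{FS} C. Fierobe, A. Sorrentino, \emph{On the existence of periodic invariant curves for analytic families of twist maps and billiards}, arXiv:2407.17090.

\bibitem{L} R. de la Llave, \emph{On necessary and sufficient conditions for uniform integrability of families of Hamiltonian systems}, in International Conference on Dynamical Systems (Montevideo, 1995), Pitman Res. Notes Math. Ser. 362, Longman, 1996, 76--109.

\bibitem{Mo} R. Moeckel, \emph{Generic bifurcations of the twist coefficient}, Ergodic Theory Dynam. Systems {\bf 10} (1990), 185--195.

\bibitem{OP} S. Oliffson Kamphorst, S. Pinto de Carvalho, \emph{Elliptic islands on the elliptical stadium}, Discrete Contin. Dynam. Systems {\bf 7} (2001), 663--674.

\bibitem{PM} R. P\'erez-Marco, \emph{Total convergence or general divergence in small divisors}, Comm. Math. Phys. {\bf 223} (2001), 451--464.

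\bibitem{P} H. Poincar\'e, \emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, Vol. I, Gauthier-Villars, Paris, 1892.

\bibitem{R} H. R\"ussmann, \emph{Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition}, Ergodic Theory Dynam. Systems {\bf 22} (2002), 1551--1573.

\bibitem{SM} C.L. Siegel, J.K. Moser, \emph{Lectures on Celestial Mechanics}, Springer, Berlin, 1971.

\bibitem{S} C. Sim\'o, \emph{Stability of degenerate fixed points of analytic area preserving mappings}, Ast\'erisque {\bf 98--99} (1982), 184--194.

\bibitem{Y} X. Yuan, \emph{Invariant Lagrangian tori near a Diophantine elliptic fixed point}, arXiv:2612.40898.

\end{thebibliography}

\end{document}
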